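# Shock development for the multidimensional compressible Euler equations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth compressible flow that steepens in the generic way reaches a codimension-two pre-shock. We continue the flow beyond any smooth nondegenerate pre-shock, in every dimension d ≥ 2, as an entropy weak solution of the full Euler system. A shock emerges with zero initial strength and satisfies all the Rankine–Hugoniot conditions. No symmetry, irrotationality, isentropy or analyticity is assumed. For periodic pre-shocks the continuation is unique in the regularity class in which it is constructed.

## 1. Introduction

Christodoulou's program [C1, C2] divides the passage from smooth flow to a shock wave into two steps.

The first step, *formation*, describes the boundary of the classical solution. This boundary consists of a pre-shock (or crease), a singular boundary and a Cauchy horizon. It was constructed by Shkoller and Vicol [SV] for two-dimensional isentropic flow, and by Abbrescia and Speck [AS1, AS2] in three dimensions with vorticity and entropy.

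The second step, *development*, constructs the shock that issues from the pre-shock. It is the stated motivation of [SV]. The best previous results are as follows.

- In one dimension, development is known for the p-system and for classes of n × n systems [Le, DY, YZ2]; see also [CWX].
- For Euler it is known in spherical symmetry [Y, CL] and in azimuthal symmetry [BDSV].
- Without symmetry it is known for scalar laws [YZ1] and for Christodoulou's *restricted* problem [C2]. The restricted problem discards the entropy and vorticity created at the shock, so its solutions do not satisfy all the Rankine–Hugoniot conditions.

To our knowledge, the unrestricted problem without symmetry has remained open. Theorem 2 solves it.

As in [C2], the datum is a classical development that is C^∞ in geometric coordinates. The formation theorems [SV, AS1, AS2] are stated at finite Sobolev regularity, and we do not count the derivatives that our argument would need in that setting. We do not claim uniqueness among all entropy solutions.

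**Method.** We build a solution up to errors O(t^∞) and remove the error by estimates with weight t^{−K}, K large. This scheme appears in Alinhac's work on rarefaction waves [A1], and high-order approximations are also used in [C2]. Two further ingredients make it close.

1. Stability of a shock degenerates with its strength. Uniform estimates for weak shocks were obtained by paradifferential methods in [FM]. We show instead that the ordinary energy flux is coercive on a combination of the derivatives t^{1/2}∂_t, t∂_x, t^{3/4}∂_y (Section 6). Differentiating a system to obtain dissipative boundary conditions is an idea of Blokhin; see [BT].
2. The solution has weak singularities on two characteristic surfaces, one of them unknown. We use conormal estimates, in the tradition of [G]. A Piola transform of the differentiated velocity prevents loss of derivatives at the unknown surface (Section 5).

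## 2. The theorem

### 2.1 Equations and coordinates

Let U = (p,u,S) be pressure, velocity and specific entropy. The equation of state is smooth, with positive density ρ, temperature and sound speed c_s. In Cartesian coordinates (**t**,**x**) put **D** = ∂_**t** + u·∇. Smooth flows satisfy 𝓛(U)U = 0, where

$$\mathcal L(U)(\pi,w,\varsigma)=\big((\rho c_s^2)^{-1}\mathbf D\pi+\operatorname{div}w,\ \ \rho\,\mathbf Dw+\nabla\pi,\ \ \mathbf D\varsigma\big).$$

The symbol A(U,ν) of 𝓛 is symmetric. Let f(U,ν) be the flux of mass, momentum and energy through the covector ν. Then ∂_U f(U,ν) is A(U,ν) multiplied on the left by an invertible matrix depending only on U.

Let Γ = Γ(y) be a codimension-two surface carrying a state U_*(y), and spacelike for the acoustic metric of U_*. Here y ranges over an open subset of ℝ^{d−1}, or over a torus. In the second, *periodic*, case spacetime is taken modulo a lattice of translations.

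Let L be a future null normal to Γ. The normal plane contains a unique line tangent to the slices **t** = const. Choose N on this line so that L − 2N is the other null normal. We use the coordinates z = (t,x,y) defined by

$$(\mathbf t,\mathbf x)=\Gamma(y)+tL(y)+xN(y).$$

Then **t** does not depend on x. We have 𝓛 = A^t∂_t + A^x∂_x + A^i∂_i, where i indexes the y variables and A^t > 0. Put B^i = (A^t)^{−1}A^i.

For small η, the matrix (A^t)^{−1}(A^x − η_iA^i) has eigenvalues λ_j(U,z,η) and spectral projectors Π_j, j = 0,1,2. A star denotes evaluation at U_*, on Γ, with η = 0. Since **D** is orthogonal to N, its normal part is parallel to L − N. Hence λ_j^* = −j. The acoustic eigenvalues λ_0 and λ_2 are simple, and λ_1 is the material eigenvalue.

Let R span ker A^x_*, and put 𝒞 = ran(Π_1^* + Π_2^*). Then

$$\langle A^i_*R,R\rangle=0,\qquad \text{the } A^i_*R \text{ are linearly independent},\qquad A^x_*<0\ \text{ on }\mathcal C. \tag{1}$$

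The first statement holds because (⟨A^μ_*R,R⟩)_μ is the ray direction L = ∂_t. For the second, R has nonzero pressure component, so the velocity rows of A(U_*,ν)R = 0 determine ν up to a scalar. Thus ν is a multiple of dx. The third follows from λ_1^*, λ_2^* < 0.

### 2.2 Pre-shocks

Let X̄(t,ξ,y) and Ū(t,ξ,y) be smooth near t = ξ = 0, with

$$\bar X=\xi^3-t\xi+O(\xi^4+|t|\xi^2+t^2),\qquad \bar U=U_*-\xi R(y)+O(\xi^2+|t|),\qquad R\ne0. \tag{2}$$

Under x = X̄ the Euler equations become

$$A(\bar U,\bar\nu)\bar U_\xi+\bar X_\xi\,(A^t\bar U_t+A^i\bar U_i)=0,\qquad \bar\nu=dx-\bar X_t\,dt-\bar X_i\,dy^i. \tag{3}$$

Consider a surface t = Θ(ξ,y) with Θ_ξ = X̄_ξP. Its conormal is dt − Θ_i dy^i − Pν̄. For j = 1,2 it is λ_j-characteristic when P equals a smooth function P_j(Θ,ξ,y,Θ_y), whose value on Γ is −1/j. Solving this Hamilton–Jacobi equation with Θ = 0 at ξ = 0 gives Θ_j = −ξ³/j + O(ξ⁴). For t > 0 these surfaces are graphs

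$$x=\mathring\phi_j(t,y)=-jt+O(t^{4/3}),$$

smooth in (t^{1/3},y). The Cauchy horizon is x = φ_2 := φ̊_2.

**Definition 1.** The pair (2) is a *pre-shock* if (3) holds, near t = ξ = 0, on

{t < 0} ∪ {ξ > 0, X̄_ξ > 0} ∪ {ξ < 0, t < Θ_2}.

It is a *formal pre-shock* if (3) holds to infinite order at t = ξ = 0.

The image of this set is the classical development, bounded by the singular boundary and the Cauchy horizon. Every pre-shock is a formal one.

The form (2) is only a normalization of the usual nondegenerate crease. On such a crease the Jacobian J of the geometric coordinates satisfies J = J_ξ = 0, J_ξξ > 0 and LJ < 0. In our coordinates this says X̄ = a(y)ξ³ − b(y)tξ + ⋯ with a,b > 0, after a translation of ξ. Rescaling ξ and L gives a = b = 1.

Evaluating (3) and its ξ-derivative on Γ gives

$$A^x_*R=0,\qquad \langle(\partial_UA^x\cdot R)_*R,R\rangle=\kappa:=\langle A^t_*R,R\rangle,\qquad\text{so that}\quad d\lambda_0^*\cdot R=1. \tag{4}$$

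For small t > 0 and ±x ≥ −t^{3/2}/4, let ξ_+ be the largest and ξ_− the smallest root of X̄ = x. Put U_± = Ū(t,ξ_±,y). For |x| ≤ t^{3/2}/4 these are smooth functions of (t^{1/2}, x/t^{3/2}, y).

**Theorem 2.** Let d ≥ 2 and let a pre-shock be given. Near each point of Γ there are a function φ(t,y), t ≥ 0, and a bounded weak solution U of the full Euler system with the following properties.

1. Outside the wedge {t > 0, φ_2 < x < φ}, U is the classical solution.
2. The front x = φ is C^∞ for t > 0. The Rankine–Hugoniot conditions for mass, momentum and energy hold across it, as do the strict Lax and entropy inequalities.
3. For t > 0, U is locally Lipschitz in x ≤ φ. It is C^∞ there, up to the shock, except on the Cauchy horizon and on a material hypersurface x = φ_1 = −t + O(t^{4/3}).
4. For some smooth γ, φ = γ(y)t² + O(t^{5/2}). The jump of U is 2t^{1/2}R + O(t), and the jump of S is comparable to t^{3/2}.

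In the periodic case the solution exists near all of Γ and is a regular development (Definition 5). Any two regular developments coincide near Γ.

### 2.3 Two classical tools

**The Hugoniot map** [L]. Let ν = dx − φ_t dt − φ_i dy^i, with (U,ν) near (U_*,dx). The nontrivial branch of f(U′,ν) = f(U,ν) is a smooth map

$$U'=\mathcal H(U,\nu)=U+\epsilon R_0+O(\epsilon^2),\qquad \epsilon=2\big(\phi_t-\lambda_0(U,z,\phi_y)\big). \tag{5}$$

Here R_0(U,z,φ_y) is the λ_0-eigenvector with dλ_0·R_0 = 1. The map 𝓗(·,ν) is an involution. Across a weak Lax shock the entropy increases, by an amount comparable to the cube of the strength.

**Continuation of shocks of nonzero strength.** Let F and U^+ be given smooth functions, and consider

$$\mathcal L(U)U=F\ \ \text{in } x<\phi,\qquad U=\mathcal H(U^+,\nu)\ \ \text{on } x=\phi. \tag{6}$$

At a point of the front, freeze the principal part of the linearized problem, with inhomogeneous boundary term g. A Lax shock is *uniformly stable* if its decaying normal modes e^{λt+iη·y}(W(x),ϕ) satisfy |ϕ| + |W(0)| ≤ C|g| whenever Re λ > 0 and |λ|² + |η|² = 1.

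*Theorem M* (Majda [Ma]; Métivier [Me, §4]). A smooth uniformly stable solution of (6) on [t_0,t_1], with all derivatives bounded, has a unique smooth continuation. This continuation persists as long as U and ∇φ have bounded Lipschitz norms, the states remain in a compact subset of the hyperbolic region, and the front remains in a compact set of uniformly stable shocks.

The references use Cartesian coordinates. Curvilinear coordinates and a given source add only smooth dependence on z and lower-order terms, which do not affect their variable-coefficient estimates or their iteration. We use Theorem M only qualitatively, away from t = 0. Uniform stability is verified in Section 6.

### 2.4 Reduction to the periodic case

**Lemma 3.** Near any point of Γ, a pre-shock coincides with a periodic formal pre-shock.

*Proof.* Put Ξ = Ū_t + B^iŪ_i, and evaluate λ_j and Π_j at η = X̄_y. The projector Π_0 has rank one and Π_0Ū_ξ ≠ 0. Hence (3) is equivalent to the existence of a smooth ϑ with

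$$\bar X_t-\vartheta\bar X_\xi=\lambda_0,\quad \Pi_0(\Xi-\vartheta\bar U_\xi)=0,\quad (\lambda_j-\bar X_t)\Pi_j\bar U_\xi+\bar X_\xi\Pi_j\Xi=0\ \ (j=1,2). \tag{7}$$

Prescribe Γ, U_*, L, ϑ and the Taylor series of

- X̄ at t = 0, of the form ξ³ + O(ξ⁴);
- Π_0^*(Ū − U_*) at t = 0, of the form −ξR + O(ξ²), with R normalized by (4);
- (1 − Π_0^*)(Ū − U_*) at ξ = 0, of the form O(t).

Let X̄_n and Ū_n be the terms of degree n in (t,ξ). At degree n − 1, the equations (7) determine, in this order, (∂_t − ϑ_*∂_ξ)X̄_n, then (∂_t − ϑ_*∂_ξ)Π_0^*Ū_n, then ∂_ξΠ_j^*Ū_n. So there is a unique formal solution. It has the form (2), and it depends on the data locally in y.

Outside a small ball, cut Γ off to its tangent plane and the remaining free data off to constants, and then periodize. The modified surface is C¹-close to that plane, hence spacelike. Sum the formal solution by Borel's lemma. Near the given point it differs from the original pair by functions flat at t = ξ = 0. Add these back with a cutoff in y. ∎

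This also gives many exact pre-shocks. Take ϑ = 0 and any analytic data with U_* genuinely nonlinear. The triangular structure just used shows that t = ξ is noncharacteristic for (7). Apply Cauchy–Kovalevskaya, taking the degree-four Taylor polynomial of the formal solution as Cauchy data. Thus every analytic spacelike Γ occurs.

From now on we fix a periodic formal pre-shock. Let χ_1(y) be a cutoff supported where it is exact, equal to 1 near the given point. For a periodic pre-shock take χ_1 ≡ 1.

## 3. The wedge

Write φ_0 = φ. We work on

Ω = {0 < t ≤ T, −2t ≤ q ≤ 0} × 𝕋^{d−1}, with s = q/t ∈ [−2,0].

Let β_j(s) equal 1 near −j and be supported in |s + j| < 1/4. The fronts x = φ_j are flattened to s = −j by

$$x=\Psi(t,q,y)=q+\sum_{j=0}^2\beta_j(s)\,(\phi_j+jt). \tag{8}$$

Define the Burgers profile r(t,q) ≥ t^{1/2} by r³ − tr = −q. Then

$$r\le Ct^{1/3},\qquad r^3/t=r-s\asymp t^{1/2}+|s|,\qquad r_q=-\frac1{3r^2-t},\qquad r_t+rr_q=0.$$

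Let 𝒮 consist of the functions that are smooth off s = −1, −2 and are bounded together with all their derivatives by

Z_0 = t∂_t + q∂_q, ∂_i, (s+1)(s+2)r³∂_q.

Let 𝒮_1 consist of the continuous f ∈ 𝒮 with r³∂_q f ∈ 𝒮. Define 𝒮_∞ like 𝒮, without the factor (s+1)(s+2).

These classes are algebras, stable under smooth functions. The logarithmic derivatives of t and r by Z_0 and r³∂_q lie in 𝒮_∞. Near s = −j, j = 1,2, a function belongs to 𝒮_1 and vanishes at s = −j exactly when it belongs to (s+j)𝒮. In Sections 3 and 4, O(w) denotes an element of w𝒮, and t^∞𝒮 is the intersection of all t^M𝒮.

Let φ̊ = γ(y)t². Let Ů be U_− written in the coordinates (8) for the fronts φ̊, φ̊_1, φ_2.

**Lemma 4.** We have Ů ∈ U_* + rR + r²𝒮_∞ and 𝓛(Ů)Ů ∈ t^∞𝒮_∞. For a suitable smooth γ,

G := (𝓗(U_−,ν) − U_+)|_{x=φ̊} ∈ t^{3/2}𝒮.

*Proof.* We have Ψ − q ∈ r⁴𝒮_∞. With ξ = −rη, the equation X̄ = Ψ becomes

η³ − (t/r²)η = 1 − t/r² + O(r).

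The η-derivative of the left side at η = 1 is at least 2. Hence η ∈ 1 + r𝒮_∞, which is the first claim. The second holds because the left side of (3) is flat on Γ and X̄_ξ ≍ r².

Put ε = t^{1/2}. On x = γt² all quantities are smooth in (ε,y), and

ξ_± = ±ε + (γ/2 + c_±(y))ε² + O(ε³).

By (4) and (5), G = ε²(5γR + G_2(y)) + O(ε³), with G_2 independent of γ.

For ξ_− ≤ ξ ≤ ξ_+ we have ν̄ = ν + ξ dt + O(ε²). So (3) gives A(Ū,ν)Ū_ξ = ξA^t_*R + O(ε²). Integrating in ξ gives f(U_+,ν) − f(U_−,ν) = O(ε³). Since f(U_+ + G,ν) = f(U_−,ν), it follows that A^x_*G_2 = 0. Thus G_2 is a multiple of R, and we choose γ to cancel it. ∎

**Definition 5.** A *perturbation of order k* is a triple

(U̇, φ̇, φ̇_1) ∈ t^k𝒮_1 × t^{k+1}𝒮 × t^{k+1}𝒮, with U̇ = 0 at s = −2.

A *candidate* is (Ů, φ̊, φ̊_1) plus a perturbation of some order k > 1. A *regular development* is a candidate that solves the Euler equations, satisfies U = 𝓗(U_+,ν) at s = 0, and has x = φ_1 as a material surface.

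For every candidate, in the coordinates (8),

$$\partial_qU=r_qR+O(r^{-1}),\qquad \partial_tU=O(r^{-1}),\qquad \Psi_t=O(r^4/t),\qquad \Psi_q=1+O(r). \tag{9}$$

## 4. A solution to infinite order

Let χ be smooth, equal to 1 on (−∞,1] and to 0 on [2,∞). For τ > 0 put

U_+^τ = U_+ + χ(t/τ)G.

Because 𝓗 is an involution, (Ů,φ̊) satisfies the jump conditions with U_+^τ exactly for t ≤ τ. Put U_+^0 = U_+. **All bounds below are uniform in τ.**

For a candidate, set e = λ_1|_{s=−1} − ∂_tφ_1 and

$$\mathcal E=(A^t)^{-1}\mathcal L(U)U-\beta_1e\,\partial_qU=\partial_tU+\sum_j\mu_j\Pi_j\partial_qU+B^i\partial_iU,$$

where μ_j = (λ_j − Ψ_t)/Ψ_q − β_1e, and λ_j, Π_j are evaluated at η = Ψ_y. By (4) and (9),

$$\mu_0=r+O(r^4/t),\qquad \mu_j+j\in r\mathcal S_1,\qquad \mu_j=-j\ \text{ at } s=-j\quad(j=1,2). \tag{10}$$

For j = 1, the last identity is the reason for subtracting β_1e. For j = 2 it holds because the trace on the horizon is fixed.

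Let 𝓔̊ be the value of 𝓔 for (Ů, φ̊, φ̊_1), and put ℓ_j = Π_j^*Π_j. The *residual* of a candidate is (E_0,E_1,E_2,e,𝒢), where

E_j = ℓ_j(𝓔 − 𝓔̊), 𝒢 = (U − 𝓗(U_+^τ,ν))|_{s=0}.

Such a quintuple, with E_j ∈ ran Π_j^*, is a *source of order k* if

- tE_0, r³E_1, r³E_2, e and 𝒢 belong to t^k𝒮;
- r³E_j ∈ t^k𝒮_1 near s = −j, for j = 1,2;
- E_2 = 0 at s = −2.

Decompose a perturbation as U̇ = (a + β_0r_qφ̇)R + b_1 + b_2, with b_j ∈ ran Π_j^*. Define the model operator Λ by its five components

$$\begin{gathered}\big[(\partial_t+r\partial_q+r_q)a+r_q\,d\lambda_0^*\cdot(b_1+b_2)\big]R,\qquad(\partial_t-\partial_q)b_1,\qquad(\partial_t-2\partial_q)b_2,\\ d\lambda_1^*\cdot\dot U|_{s=-1}-\partial_t\dot\phi_1,\qquad \big[b_1+b_2+(a-2\dot\phi_t-\dot\phi/t)R\big]_{s=0}.\end{gathered}$$

**Lemma 6.** If two candidates differ by a perturbation of order k, their residuals differ by Λ of that perturbation plus a source of order k + 1/3.

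*Proof.* Write Δ for the difference between the candidates. We have

∂_tU̇ = O(t^{k−1}), ∂_qU̇ = O(t^k r^{−3}), ℓ_j − Π_j^* ∈ r𝒮_1, Δℓ_j, Δμ_j ∈ t^k𝒮_1.

It suffices to gain a factor r in each error. The terms containing ∂_iU or 𝓔̊ contribute O(t^k), which is more than enough.

For j = 1,2, the remaining errors in ΔE_j are the terms

$$(\ell_j-\Pi_j^*)(\partial_t+\mu_j\partial_q)\dot U,\quad(\mu_j+j)\partial_q\dot U,\quad\Delta\ell_j\,(\partial_t+\mu_j\partial_q)U,\quad\Delta\mu_j\,\partial_qU,$$

up to factors in 𝒮_1. Each is O(t^k r^{−2}). Near s = −j, write ∂_t + μ_j∂_q = t^{−1}Z_0 + (μ_j − s)∂_q. By (10), every ∂_q then carries a factor s + j, which gives the 𝒮_1 bound. The same formula shows that E_2 at s = −2 depends only on the fixed trace, so it vanishes there.

For j = 0 replace μ_j + j by μ_0 − r. The first three terms are O(rt^{k−1}), by (9), (10) and t ≤ r². Near s = 0 we have Δμ_0 = dλ_0^*·U̇ − φ̇_t + O(rt^k). Away from s = 0 we have r_q = O(r/t). Hence

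ℓ_0Δμ_0∂_qU = r_q(dλ_0^*·U̇ − β_0φ̇_t)R + O(rt^{k−1}).

Since (∂_t + r∂_q + r_q)r_q = 0, the term β_0r_qφ̇ in U̇ cancels the term containing φ̇_t, up to the same error.

The formula for Δe is Taylor's formula. Finally, ∂_xU_+ = −R/(2t) + O(t^{−1/2}) at the shock, so (5) gives

Δ𝓗 = (2φ̇_t + φ̇/(2t))R + O(t^{k+1/2}).

As r_q = −1/(2t) at s = 0, this is the last component of Λ. ∎

**Lemma 7.** A source of order k > 1 is Λ of a unique perturbation of order greater than 1. This perturbation has every order k′ < k, and it has order k if E_1 = E_2 = 0. If the source is smooth and vanishes for t ≤ τ, with τ > 0, so does the perturbation.

*Proof.* We solve successively for b_j, a, φ̇ and φ̇_1. Each step is an integration forward in time along characteristics. This gives uniqueness and the last assertion.

*The components b_j.* Their data are Π_j^*𝒢 at s = 0, and b_1 = 0 at s = −2. Along a line q + jt = const,

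∫^t t′^k r^{−3} dt′ ≤ Ct^k log(1/t),

because r³ ≍ t′^{3/2} + |q|. The fields Z_0 and ∂_i commute with t(∂_t − j∂_q) and are tangent to the boundary. So all their derivatives of b_j are bounded by Ct^{k′}. No logarithm occurs if E_j = 0. The identity

(s + j)t∂_qb_j = Z_0b_j − tE_j

now gives b_j ∈ t^{k′}𝒮, and b_j ∈ t^{k′}𝒮_1 away from s = −j.

Near s = −j, the function ∂_qb_j solves the same transport equation with source in t^{k−2}𝒮. Its inflow values lie in t^{k′−1}𝒮. Taking k′ > 1 and integrating gives ∂_qb_j ∈ t^{k′−1}𝒮. The integral formula shows that b_1 is continuous at s = −1 and that b_2 vanishes at s = −2.

*The component a.* In the coordinates (r,s,y), the class 𝒮 is defined by r∂_r, ∂_i and (s+1)(s+2)(r−s)∂_s. Moreover t(∂_t + r∂_q) = (r−s)∂_s. The equation therefore prescribes

(r−s)∂_s[(3 − t/r²)a] ∈ t^k𝒮, with a = 0 at s = −2

(with k′ for k if there was a loss in the first step). Integrate in s. At fixed r we have ds/(r−s) = dt/t. The fields r∂_r and ∂_i pass under the integral with bounded coefficients. Thus a ∈ t^k𝒮_1.

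*The fronts.* It remains to integrate the equations for ∂_t(t^{1/2}φ̇) and ∂_tφ̇_1 from t = 0. ∎

**Proposition 8.** For τ > 0 there is a smooth candidate (U_a,φ_a,φ_{1,a}) with

e = 0, 𝓛(U_a)U_a ∈ t^∞𝒮_1, 𝒢 ∈ t^∞𝒮.

It differs from (Ů, φ̊, φ̊_1) by a perturbation of order 3/2 that vanishes for t ≤ τ.

*Proof.* The initial residual is (0,0,0,0,𝒢). It has order 3/2 and vanishes for t ≤ τ. By Lemmas 6 and 7, each correction raises the order of the residual by at least 1/4. Sum the corrections with cutoffs χ(t/t_n), where t_n → 0 fast enough, independently of τ. By Lemma 6 the resulting residual has every order.

Next add β_1(s)g(t,y)N to the velocity. This changes e by g/**D**t, so some g ∈ t^∞𝒮 makes e = 0. The residual still has every order.

Finally, near s = −j, j = 1,2, only the component E_j is known to lie in t^∞𝒮_1. Add to U the function

$$-\beta_j(s)\int_{-jt}^{q}\ \sum_{j'\ne j}(\mu_{j'}-s)^{-1}\,\Pi_{j'}(\mathcal E-\mathring{\mathcal E})\,dq'\ \in\ (s+j)\,t^\infty\mathcal S .$$

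It changes no trace on the three fronts. It cancels the other components of 𝓔 − 𝓔̊ modulo (s+j)t^∞𝒮, and this space is contained in t^∞𝒮_1 near s = −j. ∎

Extend U_a across x = φ_a by a Seeley extension in the variable (x − φ_a)/t^{3/2}. By Taylor's formula, 𝓛(U_a)U_a and all its derivatives are O(t^∞) for |x − φ_a| ≤ t².

## 5. The regularized problem and the error equations

Truncate the x-dependence of U_− and of the coefficients far to the left of Γ. Consider (6) with

$$U^+=U_+^\tau,\qquad F=\big[1-\mathbf 1_{x>\phi_2}\,\chi_1(y)\,(1-\chi(t/\tau))\big]\,\mathcal L(U_-)U_- .$$

The source F is smooth, because on supp χ_1 the function 𝓛(U_−)U_− vanishes just to the left of the horizon. All derivatives of F are O(t^∞) in the wedge.

The pair (U_−,φ̊) solves this problem for 0 < t ≤ τ. Let (U,φ) be its smooth continuation. The horizon is characteristic for U_−, so the usual domain-of-dependence argument gives U = U_− for x ≤ φ_2. Our task is to bound the lifespan from below, uniformly in τ.

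### 5.1 Coordinates adapted to the solution

Write D = **D**/**D**t = ∂_t + v^x∂_x + v^i∂_i. Let Ψ_a be the map (8) for the approximate solution, and let μ_a be its coefficient μ_1. Thus μ_a ∈ 𝒮_1 and μ_a = −1 at s = −1. Put

ϕ = φ − φ_a, 𝗆 = (v^x − ∂_tΨ_a − v^i∂_iΨ_a)/∂_qΨ_a.

We parametrize the true wedge by

$$x=\Psi=\Psi_a+\beta_0\varphi+\theta .$$

Here θ = 0 for t ≤ τ and for |s+1| ≥ 1/4. In the remaining strip, q is defined along particle paths, which enter the strip through both sides, by

$$Dq=\mu:=(1-\beta_1)\,\mathsf m+\beta_1\mu_a . \tag{11}$$

In (11), v is evaluated at the physical point, and Ψ_a and μ_a at (t,q,y). Equivalently,

$$D\theta=\beta_1\,\partial_qΨ_a\,(\mathsf m-\mu_a). \tag{12}$$

The functions (t,q,y) are coordinates as long as ∇θ is small. The surface s = −1 is exactly material.

We commute with

Z_0, Z_i = t∂_i (1 ≤ i < d), Z_d = ϖ(s)∂_s, where ϖ = s(s+1)(s+2).

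These fields preserve 𝒮. Put |w|_n = Σ_{|α|≤n}|Z^αw|. We use the three zones

I_0 = [−3/4,0], I_1 = [−7/4,−1/4], I_2 = [−2,−5/4].

On their overlaps Ψ = Ψ_a.

Let W = U − U_a. In I_0 the two states are compared at the same physical point. In I_1 and I_2 they are compared at the same (t,q,y). The definitions agree on the overlaps.

Below we define an error vector 𝗐_j in each zone. Let 𝗎 be the list consisting of the 𝗐_j, of W, ϕ and ∇ϕ, and of W/(s+2) in I_2.

A coefficient is *admissible* if it is a smooth function of t^{−10}𝗎 in the unit ball, with all its derivatives in that argument bounded in 𝒮. The letter c denotes such coefficients. A term is *negligible* if it has the form f + t⁵c𝗎, where f ∈ t^∞𝒮 is independent of 𝗎.

### 5.2 The differentiated system

Put δ = t^{1/4}. In the physical coordinates (t,x,y) define

$$\mathcal D=(\mathcal D_t,\mathcal D_x,\mathcal D_i)=(t^{1/2}\partial_t,\ t\,\partial_x,\ t^{3/4}\partial_i),\qquad \mathbf U=\mathcal DU.$$

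By (9), **U**_a = 𝒟U_a ∈ 𝒮. Each t∂_μ is a bounded multiple of 𝒟_μ. Differentiating the equation therefore gives

$$t\mathcal L(U)\mathbf U=Q(\delta,z,U,\mathbf U)+t\mathcal DF \tag{13}$$

with Q smooth. By Proposition 8, **U**_a satisfies the same system with a source in t^∞𝒮. In the coordinates (t,s,y),

t𝓛 = A^tZ_0 + A^iZ_i + A^n∂_s, where A^n = A(U, dq − s dt).

**The shock zone.** Put 𝗐_0 = V = 𝒟W and 𝒫_0 = t𝓛(U). In this zone t∂U_a ∈ 𝒮 and t∂**U**_a ∈ (r−s)^{−1}𝒮. Subtraction gives

$$\mathcal P_0W=cW+\text{negligible},\qquad \mathcal P_0V=cV+\frac{cW}{r-s}+\text{negligible}. \tag{14}$$

The matrix (A^n − A^x_*)/(r−s) is admissible. By (10), the eigenvalues of (A^t)^{−1}A^n are bounded away from zero, except for one that is comparable to r − s. Hence

$$(r-s)(A^n)^{-1}\ \text{ is admissible.} \tag{15}$$

**The material zone.** The functions (q+t, y) are coordinates on the Cartesian time slices. Their coordinate fields are

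X_0 = ∂_q, X_i = ∂_i + k_i(t,y)(∂_t − ∂_q),

where k_i is fixed by X_i**t** = 0. Let 𝖩 = (X_l**x**)_{0≤l<d} be the Jacobian matrix and J = |det 𝖩|. Both are smooth functions of (t,y,Ψ,∇Ψ).

In each component (π,w,ς) of **U**, replace w by its Piola transform w̃ = J𝖩^{−1}w. Call the result Ũ. The identities

J div w = Σ_l X_l w̃^l, 𝖩^T∇π = (X_lπ)_l

turn (13) into

$$\mathsf M\,tD\tilde{\mathbf U}+\sum_{l}\mathsf B^l\,tX_l\tilde{\mathbf U}=\text{terms smooth in }(\delta,z,U,\tilde{\mathbf U},\nabla\Psi,tD\nabla\Psi,t\mathcal DF).$$

Here 𝖬 = (**D**t) diag(J/(ρc_s²), ρ𝖩^T𝖩/J, 1) is positive definite. The matrix 𝖡^l is the *constant* symmetric matrix that exchanges π and w̃^l. We have tX_0 = ∂_s, whereas

tX_i = Z_i + k_i(Z_0 − (s+1)∂_s), tD = Z_0 + v^iZ_i + (μ − s)∂_s.

These last fields are combinations of the Z's, because μ − s = μ_a − s ∈ (s+1)𝒮 near s = −1.

Apply t∇_{t,q,y} to (12). This expresses tD∇θ as a smooth function of

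𝖸 = (U, θ/t, ∇θ, Ũ),

with coefficients in 𝒮. Indeed t∇U is such a function, and t∇μ_a and t∇²Ψ_a belong to 𝒮. The same holds for tD(θ/t) and Z_0U. In particular, no second derivative of θ remains on the right side. We obtain a closed symmetric system

$$\mathsf B\,\partial_s\mathsf Y+\sum_{l=0}^d\mathsf A^l(\mathsf Y)Z_l\mathsf Y=\mathsf G(\mathsf Y)+\text{negligible},\qquad \mathsf B\ \text{constant},\quad\mathsf A^0>0. \tag{16}$$

The vector 𝖸_a = (U_a,0,0,Ũ_a) belongs to 𝒮 and solves (16) modulo t^∞𝒮.

**The horizon zone.** The matrix A^n at s = −2 is the same for U and U_a. It is positive semidefinite, and its kernel is a line transversal to {π = 0}. So there is an invertible P(t,y) ∈ 𝒮 with P^TA^nP = diag(0,I) at s = −2.

Then 𝖸 = (U, P^{−1}**U**) also satisfies a system of the form (16). The coefficient 𝖠^d now depends in addition on (U − U|_{s=−2})/(s+2).

In both outer zones put 𝗐_j = 𝖸 − 𝖸_a, and let 𝒫_j be the operator in (16). Subtraction gives

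$$\mathcal P_1\mathsf w_1=c\,\mathsf w_1+\text{negligible},\qquad \mathcal P_2\mathsf w_2=c\,\mathsf w_2+\frac{cW}{s+2}+\text{negligible}. \tag{17}$$

We record two properties.

**(P1)** At s = −2 we have 𝖡𝗐_2 ∈ t^∞𝒮. Indeed W = 0 there, so 𝒟W = (𝒟s)∂_sW, and the equations give A^n∂_sW ∈ t^∞𝒮.

**(P2)** Let 𝗐′ ∈ ran 𝖡 and 𝗐″ ∈ ker 𝖡 be the components of 𝗐_j. After multiplication by an invertible matrix, the ker 𝖡 rows of (17) are scalar transport equations for the components of 𝗐″. They run along fields Z_0 + Σ_{l≥1}c^lZ_l and have additional sources cZ𝗐′. In I_1 this holds because the 𝖡^l vanish on ker 𝖡 × ker 𝖡. In I_2 it holds because the kernel is one-dimensional for each component of **U**.

## 6. The boundary inequality

Fix T_1 ≤ T. For K large put

$$\|w\|_m^2=\int_{t\le T_1}t^{-2K}|w|_m^2\,\frac{dt}{t}\,ds\,dy .$$

Let [w]_m be the corresponding norm on s = 0. Put n_0 = d + 5. For n ≥ n_0 consider the hypothesis

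$$|\mathsf u|_{n_0}\le t^{20},\qquad |\mathsf u|_n\le C_nt^{20}\qquad (t\le T_1). \tag{B$_n$}$$

Let m ≤ 2n − 2. In a product carrying at most m + 1 derivatives, at most one factor carries more than n. Hence (B_n) implies

$$|cw|_m\le C_n\big(|w|_m+t^{-10}|\mathsf u|_m|w|_{n-2}\big). \tag{18}$$

In every use below, |w|_{n−2} ≤ C_n t^{18}. So the last term is at most C_n t⁸|𝗎|_m.

At s = 0 decompose

V_μ = a_μR + δb_μ, with b_μ ∈ 𝒞, for μ = t, x, i.

Define

$$\Phi_{tt}=t^{1/2}\varphi_{tt},\quad\Phi_{ti}=t^{3/4}\varphi_{ti},\quad\Phi_{il}=t\varphi_{il},\qquad \mathsf z=(a,b,\Phi),\qquad \mathsf l=(t^{-1/2}\varphi_t,\ t^{-1/4}\varphi_i,\ t^{-3/2}\varphi).$$

Hardy's inequality in time, K[w]_0 ≤ [Z_0w]_0, gives

$$[\delta\mathsf l]_m+[\delta\mathsf z]_{m-1}\le C_mK^{-1}[\delta\mathsf z]_m. \tag{19}$$

For a constant ε_0 > 0 define the flux

$$\mathcal F(V)=\langle A^n(V_t+V_x),V_t+V_x\rangle+\varepsilon_0\sum_i\langle A^nV_i,V_i\rangle+\varepsilon_0^2\langle A^nV_t,V_t\rangle .$$

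**Proposition 9.** There are ε_0, c_0, T > 0, independent of n and τ, with the following property. Under (B_n), for K sufficiently large depending on n,

$$\sum_{|\alpha|\le m}\int_{s=0}t^{-2K}\mathcal F(Z^\alpha V)\,\frac{dt}t\,dy\ \ge\ c_0[\delta\mathsf z]_m^2-C_{n,K}.$$

Moreover, the front is a uniformly stable Lax shock for 0 < t ≤ T_1.

*Proof.* By (1) there are unique R^i ∈ 𝒞 with A^x_*R^i = A^i_*R. Also by (1), the matrix g^{il} = −⟨A^x_*R^i,R^l⟩ is positive definite.

*Step 1: the jump conditions.* Expand W = 𝓗(U_+^τ,ν) − U_a about φ = φ_a. Up to t^∞𝒮 and a remainder quadratic in (ϕ,∇ϕ),

$$W=h^t\varphi_t+h^i\varphi_i+h\,\varphi/t,$$

where, with remainders in the sense of 𝒮,

$$h^t=2R+O(\delta^2),\qquad h=R+O(\delta^2),\qquad h^i=\delta^2\big(2R^i+O(1)R\big)+O(\delta^4). \tag{20}$$

To verify this, use (5) with ϵ = 2δ² + O(δ⁴). The first formula is immediate. The second uses t∂_xU_+ = −R/2 + O(δ²) and t∂_xU_a = −R/2 + O(δ²). For the third, (1) gives ∂_ηλ_0 = O(δ²). Differentiating the eigenvector equation gives A^x_*∂_{η_i}R_0 = A^i_*R on Γ, so that ∂_{η_i}R_0 − R^i is a multiple of R there.

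Write ≡ for equality modulo δc𝗓 + c𝗅 + t^∞𝒮. On the boundary, the coefficients c depend on 𝗎 only through (ϕ,∇ϕ). In particular δ^{−2}W ≡ 0.

Differentiate the expansion of W along the front, by t^{1/2}∂_t and t^{3/4}∂_i. Since ∇φ = O(t), these fields differ from 𝒟_t and 𝒟_i by O(δ²)𝒟_x. The principal terms are

V_t = h^tΦ_tt + δ^{−1}h^lΦ_tl + ⋯, V_i = h^tΦ_ti + δ^{−1}h^lΦ_il + ⋯.

By (20), the lower-order linear terms have the form O(𝗅)R + O(δ𝗅). The quadratic terms contain a factor of 𝗎, which makes their coefficients t times admissible. Hence

$$a_t\equiv2\Phi_{tt},\qquad b_t\equiv2R^l\Phi_{tl},\qquad a_i\equiv2\Phi_{ti},\qquad b_i\equiv2R^l\Phi_{il}. \tag{21}$$

*Step 2: the interior equation.* At s = 0, the first equation of (14) reads

δ²A^tV_t + A^xV_x + δA^iV_i = cW + negligible.

There U = U_* + δ²R + O(δ⁴). By (4),

$$A^\mu=A^\mu_*+O(\delta^2),\qquad\langle A^xR,R\rangle=\kappa\delta^2+O(\delta^4). \tag{22}$$

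Dividing the equation by δ gives A^x_*b_x + a_iA^i_*R ≡ 0. Pairing it with R, dividing by δ² and using (1) gives κ(a_t + a_x) + ⟨A^i_*R,b_i⟩ ≡ 0. With (21), these become

$$b_t+b_x\equiv0,\qquad \kappa(a_t+a_x)\equiv2g^{il}\Phi_{il}. \tag{23}$$

*Step 3: coercivity.* At s = 0 we have A^n = A^x + O(δ⁴). So (22) gives

$$\delta^{-2}\langle A^n(aR+\delta b),aR+\delta b\rangle=\kappa a^2+\langle A^x_*b,b\rangle+O(\delta)(a^2+|b|^2).$$

The second term on the right is negative. By (23), it is absent for the combination V_t + V_x. Up to the errors in ≡, the quantity δ^{−2}𝓕(V) is therefore at least

$$\frac4\kappa\,(g^{il}\Phi_{il})^2+\varepsilon_0\Big(4\kappa\sum\Phi_{ti}^2-C\sum\Phi_{il}^2\Big)+\varepsilon_0^2\Big(4\kappa\,\Phi_{tt}^2-C\sum\Phi_{ti}^2\Big). \tag{24}$$

The elliptic estimate on the torus gives

Σ‖Φ_il‖_{L²_y} ≤ C‖g^{il}Φ_il‖_{L²_y} + C‖tϕ‖_{L²_y}.

Thus, for small ε_0, the y-integral of (24) controls ‖Φ‖² modulo C‖𝗅‖². By (21) and (23), it controls all of 𝗓. The errors δc𝗓 are absorbed by taking T small.

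Now apply Z^α to (21) and (23). The top-order terms obey the same relations with the same constants, so T does not depend on α. By (18), the other terms are bounded by C_n(|𝗓|_{m−1} + |𝗅|_m) + O(t^∞). They are absorbed by (19) when K is large.

*Step 4: uniform stability.* The Lax inequalities hold because

λ_0(U_+^τ) = −δ² + O(t), φ_t = O(t), λ_0(U) = δ² + O(t).

Consider a decaying normal mode of the frozen problem with Re λ > 0. Each of its derivatives is again such a mode. The energy identity shows that each has nonpositive flux, so 𝓕(V) ≤ 0. Steps 1–3 apply to this mode, with 𝗅 replaced by terms bounded by C(t)|g|. They give |𝗓| ≤ C(t)|g|. This is uniform stability, with constants that are locally uniform in t > 0. ∎

## 7. Uniform estimates

**Proposition 10.** If (B_n) holds, then |𝗎|_{n+1} ≤ C_{n,M}t^M for every M. The constants are independent of τ and T_1.

*Proof.* Take m = 2n − 2. Let ω_j(s) be a partition of unity subordinate to the three zones. Put

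𝒩 = Σ_j‖ω_j𝗐_j‖_m, ℬ = [δ𝗓]_m.

Both are finite, since the errors are smooth and vanish for t ≤ τ.

*Step 1: auxiliary quantities.* In I_0 and I_2 we have ∂_sW = Ψ_q𝒟_xW. In I_0 we have r − s ≍ δ² + |s|, so Hardy's inequality in s gives

$$\Big\|\frac W{r-s}\Big\|_{m,I_0}\le C\|\partial_sW\|_{m,I_0}+C[\delta^{-1}W]_m .$$

The last term is at most C[δ𝗅]_m + C_K, because δ^{−2}W = c𝗅 modulo t^∞𝒮. In I_2, W vanishes at s = −2, so W/(s+2) is an average of ∂_sW. Hardy's inequality bounds its Z-derivatives by those of ∂_sW, both in L² and in L^∞.

On the overlaps, the differentiated unknowns are related by invertible matrices in 𝒮. With (18) and (19) we obtain

$$\|\mathsf u\|_m+\|W/(r-s)\|_{m,I_0}\le C_n(\mathcal N+K^{-1}\mathcal B)+C_{n,K}. \tag{25}$$

*Step 2: commutation.* For each field Z and each zone,

$$Z\mathcal P_j=\mathcal P_jZ+c\,\mathcal P_j+\sum_l c^lZ_l,$$

where the coefficients are admissible functions of (𝗎,Z𝗎).

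In the outer zones this holds because 𝖡 is constant and 𝖡∂_s = 𝒫_j − Σ𝖠^lZ_l. In the shock zone, ZA^n contains the factor r − s. So (ZA^n)(A^n)^{−1} is admissible by (15), and we substitute A^n∂_s = 𝒫_0 − A^tZ_0 − A^iZ_i.

Iterate this formula and use (14), (17), (18) and (25). For |α| ≤ m we get

$$\|\mathcal P_jZ^\alpha(\omega_j\mathsf w_j)\|_0\le C_n(\mathcal N+K^{-1}\mathcal B)+C_{n,K}.$$

*Step 3: energy.* Each 𝒫_j is symmetric, with positive coefficient of Z_0. The divergence of its coefficients is bounded. In I_0 this uses t∂_xU = O(1).

Pair the equations with t^{−2K}Z^α(ω_j𝗐_j) and integrate. In I_0 do this for V_t + V_x, V_i and V_t, with weights 1, ε_0 and ε_0².

The term at t = T_1 is nonnegative. The term at s = −2 is bounded by (P1). The term at s = 0 is the flux of Proposition 9. Therefore

$$K\mathcal N^2+\mathcal B^2\le C_n(\mathcal N^2+K^{-1}\mathcal B^2)+C_{n,K}. \tag{26}$$

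For all large K, this and (25) give ‖𝗎‖_m + ℬ ≤ C_{n,K}. The additive constant in (26) comes only from the terms in t^∞𝒮 that are independent of 𝗎.

*Step 4: pointwise bounds.* The equations express ∂_sV in I_0, and ∂_s𝗐′ in the outer zones, through Z-derivatives. They lose at most a fixed power of t. Since K is arbitrary, Sobolev's inequality shows that V and 𝗐′ are O(t^∞), together with m − 1 − d ≥ n + 2 of their Z-derivatives. The same holds for ϕ and ∇ϕ, for W in I_0, and for all of 𝗎 away from the three fronts.

It remains to bound 𝗐″ near s = −1 and s = −2. Apply up to n + 1 fields Z to the transport equations (P2), and integrate along their trajectories. Along these, log t increases at unit speed. Let H be the supremum of t^{−M}|𝗐″|_{n+1} over the zone. By (18) and the L^∞ Hardy inequality,

H ≤ C_nM^{−1}H + C_{n,M}.

Taking M large completes the proof. ∎

## 8. Proof of Theorem 2

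**Existence.** The error 𝗎 vanishes for t ≤ τ. While (B_{n_0}) holds, Proposition 10 gives

|𝗎|_{n_0} ≤ Ct^{21} ≤ t^{20}/2,

provided T is small, independently of τ. These bounds keep (t,q,y) a coordinate system and keep the Lipschitz norms bounded for t ≥ τ. Proposition 9 gives uniform stability. By Theorem M and continuity, the solution exists up to time T. Induction on n in Proposition 10 then gives

|𝗎|_n ≤ C_{n,M}t^M on (0,T], for all n and M.

Near the shock, the equation and (15) give the same bounds for all normal derivatives.

Let τ → 0. By Arzelà–Ascoli, a subsequence of U_a, Ψ_a, Ψ and U∘Ψ converges locally uniformly for t > 0. The convergence is smooth away from s = −1, −2, and all the bounds persist in the limit.

The limit satisfies U = 𝓗(U_+,ν) on the shock and U = U_− on the horizon. Where χ_1 = 1, it solves the Euler equations classically off the material surface φ_1 = Ψ|_{s=−1}, and it is continuous across that surface.

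Our map Ψ differs from the map (8) for these fronts by an element of (s+1)t^∞𝒮. In the variable log|s+1|, this is a change of coordinates that equals the identity up to O(t^∞), with all derivatives. So the limit differs from (Ů, φ̊, φ̊_1) by a perturbation of order 3/2. In the periodic case it is a regular development.

Glue the limit to the classical solution. Continuity across the two characteristic surfaces and the jump conditions give the weak form of the equations away from Γ. The solution is bounded and Γ has codimension two. Cutting off an ε-neighborhood of Γ therefore produces an error O(ε), and the weak form holds across Γ as well. The same argument applies to the entropy inequality.

The asymptotics follow from Lemma 4, the order 3/2 of the perturbation, and the cubic law for the entropy jump. With Lemma 3, this proves statements 1–4.

**Uniqueness.** Consider two regular developments of a periodic pre-shock. They differ by a perturbation of some order k > 1. Their residuals, with τ = 0, have every order. By Lemma 6, Λ of the difference is a source of order k + 1/3. By Lemma 7, the difference has order k + 1/4. Iterating, it has every order.

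Use the first development as U_a in Section 5 and the second as U. We must construct the coordinate (11). Let q′, s′ and μ′ = Dq′ belong to the flattening (8) of the second development. Seek q in the form q + t = e^ζ(q′ + t), with ζ = 0 on |s′+1| = 1/4. Then (11) becomes

$$tD\zeta=\frac{\mu+1}{s+1}-\frac{\mu'+1}{s'+1}.$$

The right side belongs to t^∞𝒮 when ζ = 0. By (10), its ζ-derivatives lie in t^{1/3}𝒮. In the variables (log t, log|s′+1|, y), the field tD has constant coefficients up to t^{1/3}𝒮. Grönwall's inequality, applied to ζ and its derivatives, gives ζ ∈ t^∞𝒮. Hence 𝗎 ∈ t^∞𝒮, and (B_{n_0}) holds for small t.

The energy identity with m = 0 remains valid for these solutions. Integrate on each side of s = −1. The vector 𝖡𝖸 consists of 𝒟p and the normal components of 𝒟u. The Euler equations express these through tangential derivatives, modulo (s+1)𝒮. Thus 𝖡𝖸 is continuous, and the two boundary terms cancel. In the same way, 𝖡𝗐_2 tends to zero at s = −2.

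Both solutions are exact, so the terms independent of 𝗎 now vanish. The residual of the extension of U_a vanishes at x = φ_a, and so it contributes only a term t⁵cϕ. Thus (26) holds with no additive constant. Taking K large gives 𝒩 = ℬ = 0, and (25) gives 𝗎 = 0. The two developments coincide near Γ. ∎
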